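\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\br}{\mathbf r}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\preceq}
\DeclareMathOperator{\Hdim}{H.\!dim}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation}{Notation}

\title[Interval exchanges with $k$ ergodic measures]
{Hausdorff dimension of the set of interval exchanges with $k$ ergodic measures}
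\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every Rauzy class of genus $g$ and every $2\le k\le g$ we compute the
Hausdorff dimension of the set of minimal interval exchanges with exactly $k$
ergodic measures, answering a question of Chaika and Masur.
The codimension is $\frac{k-1}2$ in the hyperelliptic classes.
In all other classes it is $\frac12$ whatever the value of $k$, with one
exception: it is $1$ when $k=g$ and the spin structure is even.
As an application we find, for almost every translation surface, the dimension
of the set of directions with exactly $k$ ergodic measures.
\end{abstract}
\maketitle

\section{Introduction}
Let $\pi$ be an irreducible permutation of $d$ letters and let $T_\lambda$ be
the interval exchange with permutation $\pi$ and lengths $\lambda\in\R^d_+$.
We call $T_\lambda$ \emph{minimal} if all its infinite orbits are dense.
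Once marked points are forgotten, the suspensions of $T_\lambda$ lie in one
connected component $\cH$ of a stratum of translation surfaces, of some genus $g$.
A minimal $T_\lambda$ has at most $g$ ergodic invariant probability measures
\cite{Ka73,Ve78}, and for almost every $\lambda$ it has only one \cite{Ma82,Ve82}.
Let $N_k(\pi)$ be the set of $\lambda$ in the unit simplex for which $T_\lambda$
is minimal and has exactly $k$ of them.

The components of a stratum are distinguished by being hyperelliptic or not and,
when all zeros have even order, by the parity of a spin structure \cite{KZ03}.
Put
$$c_k(\cH)=\begin{cases}
 k-1&\text{if $\cH$ is hyperelliptic,}\\
 2&\text{if $\cH$ is not hyperelliptic, is even, and $k=g$,}\\
 1&\text{in all other cases.}\end{cases}$$
Our main result is
\begin{theorem}\label{thm:main}
For every irreducible $\pi$ of genus $g$ and every $2\le k\le g$,
$$\Hdim N_k(\pi)=d-1-\frac{c_k(\cH)}2.$$
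\end{theorem}

Thus in most Rauzy classes the exchanges with the largest possible number of
ergodic measures form a set of the same dimension as those with two.
The integer $c_k$ is the least number of linear conditions on $\lambda$ that break
the suspension into $k$ homologically independent invariant pieces.
Requiring the $k$ measures to live on a minimal system halves this codimension.

\subsection*{Divergent trajectories}
Let $\cN_k\subset\cH$ be the set of surfaces whose vertical flow is minimal with
exactly $k$ ergodic measures. For $k\ge2$, Masur's criterion \cite{Ma92} says that
their trajectories under the Teichm\"uller flow $g_t=\diag(e^t,e^{-t})$ are divergent.
In period coordinates $\cN_k$ is the product of a set of real parts with an open
set of imaginary parts (see \S\ref{S:sep}). Hence
\begin{corollary}\label{cor:main}
For $2\le k\le g$, the set $\cN_k$ has Hausdorff codimension $\frac12c_k(\cH)$ in $\cH$.
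\end{corollary}

\subsection*{Related results}
Cheung \cite{Ch11} found the dimension of the set of divergent trajectories of
$\diag(e^t,e^t,e^{-2t})$ on $\SL_3\R/\SL_3\Z$, and compared it with what was then
known for Teichm\"uller flows. On any one surface the non-uniquely ergodic
directions have dimension at most $\frac12$ \cite{Ma92}. This bound is attained
\cite{Ch03}, and on a typical surface of genus at least two the dimension is
positive \cite{MS91}.

The closest earlier work is that of Athreya and Chaika \cite{AC15} for $d=4$ and of
Chaika and Masur \cite{CM20} for all hyperelliptic Rauzy classes. They show that the
non-uniquely ergodic exchanges in these classes have codimension $\frac12$.
Wei \cite{We26} recently obtained dimension $\frac12$ for the nonergodic directions
on typical surfaces in a nonhyperelliptic component of $\cH(g-1,g-1)$.
The exchanges built in \cite{CM20} have two ergodic measures, and the introduction
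of that paper asks for the dimension when there are $k$.
Examples with $k\ge3$ go back to Sataev \cite{Sa75}, and Fickenscher \cite{Fi14}
showed that $k=g$ occurs in every Rauzy class. As far as we know, the dimension
had not been determined for any $k\ge3$.

\subsection*{Further applications}
For $X\in\cH$ let $\Theta_k(X)$ be the set of directions in which the flow is minimal
with exactly $k$ ergodic measures. In \S\ref{S:directions} we deduce
\begin{theorem}\label{thm:directions}
Let $2\le k\le g$. For almost every $X\in\cH$, the set $\Theta_k(X)$ has Hausdorff
dimension $\frac12$ if $c_k(\cH)=1$, has dimension $0$ if $c_k(\cH)=2$, and is empty
if $c_k(\cH)\ge3$.
\end{theorem}

Here is the idea of the proof of Theorem~\ref{thm:main}.
If there are $k$ ergodic measures, then at every late time the trajectory has $c_k$
independent short saddle connections. By a counting theorem of Eskin, Mirzakhani and
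Rafi, this happens up to time $t$ on a set of measure about $e^{-c_kt}$.
Time $t$ resolves the scale $e^{-2t}$, which gives the upper bound (\S\ref{S:upper}).

For the lower bound we find in \S\ref{S:sep} a normal form in which $c_k$ thin bands
join $k$ otherwise independent pieces. We let the pieces evolve freely for long
periods, and exchange a small amount of mass between them at the end of each period
(\S\S\ref{S:bands} and \ref{S:lower}). The resulting Cantor set is far from conformal.
What makes its dimension computable is that all the constraints are transverse to one
fixed subspace, and that this subspace is expanded at the fastest possible rate.

Several ingredients are borrowed. Our normal forms are close to the piecewise order
reversing permutations of \cite{Fi14} and to the configurations of \cite{EMZ03}.
Rauzy paths on which some letters always lose are used in \cite{CM20}, and our twists
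are those of Penner \cite{Pe88}. Lemma~\ref{lem:short} refines the proof of Masur's
criterion in the manner of McMullen \cite{Mc13}.

\section{Separating families and normal forms}\label{S:sep}
Fix $\cH$ and $2\le k\le g$, and write $c=c_k(\cH)$. Forgetting marked points leaves
the vertical flow unchanged and is a linear surjection in period coordinates, so it
preserves codimensions. We therefore assume there are none. Then
$d=\dim H^1(S,\Sigma;\R)$, where $S$ is the underlying surface and $\Sigma$ is the
set of zeros.

A \emph{product chart} is a small period chart $\{x+iy:x\in U,\ y\in U'\}$.
In it the vertical measured foliation depends only on $x$ and the horizontal one only
on $y$. So $\cN_k$ has the form $N\times U'$. For $X=x+iy$ let $D(X)$ be the infimum
of $\Hdim(N\cap V)$ over neighborhoods $V$ of $x$.

\begin{lemma}\label{lem:local}
The function $D$ is constant on $\cH$, and $D=\Hdim N_k(\pi)+1$ for every $\pi$ whose
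suspensions lie in $\cH$.
\end{lemma}
\begin{proof}
If $R$ is the matrix of a Rauzy loop at $\pi$, then $T_{R\lambda}$ is a tower over
$T_\lambda$. So $R$ maps the cone over $N_k(\pi)$ into itself. Every open subset of
the simplex contains the projective image of the whole simplex under such an $R$,
because the Rauzy diagram is strongly connected and almost every Rauzy path determines
a single point. Hence $N_k(\pi)$ has the same dimension in every open set.

A surface without horizontal saddle connections is a suspension of an exchange of $d$
intervals \cite[\S5]{Yo10}, and the lengths are then linear coordinates for the real
part. Applying this for one typical $y\in U'$ shows that $D$ is constant on a product
chart. As $\cH$ is connected, the lemma follows.
\end{proof}

Theorem~\ref{thm:main} and Corollary~\ref{cor:main} are thus equivalent to
$D=d-\frac c2$.

\subsection{Separating families}
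\begin{definition}
A family $G$ of saddle connections with disjoint interiors is \emph{$k$-separating}
if distinct components of $X\setminus G$ contain cylinders $C_1,\dots,C_k$ whose cores
are linearly independent in $H_1(S;\R)$. The \emph{rank} of $G$ is the dimension of
its span in $H_1(S,\Sigma;\R)$.
\end{definition}

\begin{lemma}\label{lem:hyp}
Let $\cH$ be hyperelliptic and let $G$ be a family of disjoint saddle connections
invariant under the hyperelliptic involution. If $k$ components of $X\setminus G$
contain a cylinder, then $G$ has rank at least $k-1$.
\end{lemma}
\begin{proof}
All of $\Sigma$ maps to one point $P$ of the quotient sphere. If a cylinder were not
preserved by the involution, the core of its image would have $P$ on both sides.
So each cylinder is preserved, and contains branch points in its interior.

The image of $G$ consists of loops at $P$ and of arcs from $P$ to branch points.
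The regions cut out by the loops are the vertices of a tree. A region that contains a
branch point has connected preimage, even after the arcs are removed. So our $k$
cylinders map to $k$ different regions. Choose $k-1$ of the loops which separate these
regions from one another, and lift them to $e_1,\dots,e_{k-1}\in G$.
For each $i$ there is an arc joining two branch points that crosses the $i$th loop
once and avoids the other chosen loops. Its preimage is a closed curve in
$S\setminus\Sigma$ which meets $e_i$ once and misses the other $e_j$.
Hence the $e_i$ are independent.
\end{proof}

When all zeros have even order, $q(\gamma)=\ind(\gamma)+1$ defines a quadratic form on
$H_1(S;\Z/2)$, where $\ind$ is the winding number of a simple closed curve.
The parity of $\cH$ is its Arf invariant $\sum q(\alpha_i)q(\beta_i)$, computed in any
symplectic basis \cite{KZ03}.

\begin{lemma}\label{lem:even}
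If $\cH$ is even, every $g$-separating family has rank at least $2$.
\end{lemma}
\begin{proof}
Suppose $G$ has rank one. Saddle connections represent primitive classes, so all
members of $G$ are homologous to one of them, $w$. Perturb $X$ so that parallel saddle
connections are homologous, and add to $G$ all those homologous to $w$. The new ones
have zero intersection number with the cores, so they miss the $C_i$.

Now $G$ cuts $X$ into cyclically arranged pieces, each bounded by two copies of $w$
\cite{EMZ03}. Gluing the two copies turns a piece into a closed translation surface.
So a piece whose completion has one boundary circle is a slit surface of positive
genus, and a piece of genus zero is a cylinder.

If $w$ joins distinct zeros, all pieces are slit surfaces. There are at least $g$ of
them, so they are $g$ slit tori. The two zeros then have order $g-1$, so $g$ is odd.
Each torus contributes $1$ to the Arf invariant, which is therefore odd.

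If $w$ is a loop, its class is nonzero and orthogonal to all the pieces, so their genera
add up to at most $g-1$. All cylinder pieces have core homologous to $w$. By the
independence of the cores, there is a cylinder piece, with core $\alpha_0$, and there are
$g-1$ pieces of genus one.

Suppose one of the latter has two boundary circles, with corner angles
$\theta_1,\theta_2$. Gauss--Bonnet gives $(\theta_1-\pi)+(\theta_2-\pi)\le4\pi$.
A curve running along the $i$th boundary has index $\pm(\theta_i-\pi)/2\pi$. This is even,
since the curve is homologous to $\alpha_0$. So some $\theta_i$ equals $\pi$, and the
piece contains a cylinder along that boundary. The far side of this cylinder lies in $G$,
so it is the whole piece, which is absurd.

Hence the pieces are cylinders and $g-1$ slit tori. Let $\beta_0$ cross each member of
$G$ once, passing through each torus by going around the end of its slit. Each torus
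contributes $\pm1$ to its index, so $q(\beta_0)\equiv g$. The Arf invariant is
$(g-1)+q(\alpha_0)q(\beta_0)\equiv1$, and again $\cH$ is odd.
\end{proof}

\subsection{Block surfaces}
A \emph{block} is an irreducible permutation $B=\binom W{W'}$, written as a top and a
bottom word. It is \emph{trivial} if it has one letter. Let $[n]$ denote the order
reversing block on $n$ letters.

Given a cyclic list of blocks $B_1,\dots,B_m$ on disjoint alphabets, take a horizontal
cylinder of height one. Label its top boundary $W_1\cdots W_m$ and its bottom boundary
$W'_1\cdots W'_m$, and glue equal labels. The lengths of the letters and the twist
$\sigma$ of the cylinder are linear coordinates for the real part of the resulting
surface. The stratum component depends only on the list. For a suitable choice of the
sign of $\sigma$, a cross-section of the vertical flow is the circle map obtained by
applying the exchanges $B_i$ on consecutive arcs and then rotating by $\sigma$.

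The list $([1],[d-2])$ is the usual model of a hyperelliptic component. On the other hand,
\begin{equation}\label{nonhyp}
\text{a list of three or more blocks is never hyperelliptic.}
\end{equation}
Indeed, take $\sigma=0$ and integer lengths. The vertical saddle connections between the
blocks are homologous, and they cut out at least three pieces filled by vertical
cylinders. Now apply Lemma~\ref{lem:hyp} to all saddle connections in their class.

\begin{lemma}\label{lem:insert}
Suppose a list contains a trivial block $a$, with left endpoint $P$. Insert order reversing
blocks just to the left of $a$. Let $n_0,\dots,n_{j-1}$ be the sizes of the odd ones, from
left to right, and put $n_j=1$ for $a$ itself. Let $e_i$ be the total size of the run of
inserted even blocks that immediately precedes the block of size $n_i$.
\begin{enumerate}
\item[(a)] The order of $P$ rises by $\frac{n_0-1}2+e_0$, and $j$ new points appear, of
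orders $\frac{n_{i-1}+n_i}2-1+e_i$ for $1\le i\le j$.
\item[(b)] If all orders are even, inserting one block $[1]$ or $[2]$ preserves the parity,
and inserting one block $[4]$ or $[5]$ changes it.
\end{enumerate}
The same holds on the right of $a$.
\end{lemma}
\begin{proof}
Each corner on the boundary of the cylinder has angle $\pi$. Number the corners of $[n]$ as
$t_0,\dots,t_n$ on top and $b_0,\dots,b_n$ on the bottom. The gluing identifies $t_i$ with
$b_{n-i\pm1}$. This produces two chains, each passing through $n-1$ interior corners.
They join $t_0$ to $t_n$ and $b_0$ to $b_n$ if $n$ is even. They join $t_0$ to $b_0$ and
$t_n$ to $b_n$ if $n$ is odd. Counting corners gives (a).

For (b), take $\sigma=0$. Let $h$ be the horizontal core, and let $\gamma_\ell$ be the closed
geodesic joining the two copies of a letter $\ell$. These curves generate homology and all
have $q=1$. Each $\gamma_\ell$ meets $h$ once. Two of them meet when their letters are
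inverted in a block.

For $n=2,4$ the curves of the new block span a nondegenerate subspace of Arf invariant $1$.
Its orthogonal complement is the old space, with $h$ replaced by the sum $h'$ of $h$ and the
$n$ new curves. We have $q(h')=1+n+\binom n2$, which is $0$ for $n=2$ and $1$ for $n=4$.
Changing the value at $h$ adds the linear form dual to $\gamma_a$, and this changes the Arf
invariant by $q(\gamma_a)=1$. So the total change is $0$ for $n=2$ and $1$ for $n=4$.

For $n=1,5$ the sum of the new curves is homologous to $\gamma_a$ modulo $2$. So $[1]$ has no
effect, and $[5]$ has the effect of $[4]$.
\end{proof}

\begin{proposition}\label{prop:normal}
The component $\cH$ is given by a list with at least one trivial block and exactly $k-c$
nontrivial blocks. If $c\ge2$, one of them can be taken to be $[n]$ with $n\ge2c$.
\end{proposition}
\begin{proof}
If $\cH$ is hyperelliptic, use $([1],[d-2])$. For the other cases we need the following.

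\textbf{Claim.} Let $m_1,\dots,m_j\ge1$ and $p\ge0$ have sum $2r$. By inserting blocks $[1]$,
$[2]$ and $[3]$, exactly $r$ of them nontrivial, we can raise the order of $P$ by $p$ and
create zeros of orders $m_1,\dots,m_j$. If all $m_i$ are even, no block $[3]$ is needed.

Starting from $n_j=1$, put $n_{i-1}=n_i$ if $m_i$ is even and $n_{i-1}=4-n_i$ otherwise.
Then $\frac{n_{i-1}+n_i}2-1$ is at most $m_i$ and has the same parity. The same holds for
$\frac{n_0-1}2$ and $p$. Make up the differences with blocks $[2]$. Each nontrivial block
raises the genus by one, so there are $r$ of them. This proves the claim.

Let $\cH$ be nonhyperelliptic, with zeros of orders $m_1,\dots,m_s$. Apply the claim to the
torus $([1])$, with $j=s-1$ and $p=m_s$. We get a list in the right stratum with $g-1$
nontrivial blocks, and it is odd if the parity is defined. By (\ref{nonhyp}) and \cite{KZ03}
it gives $\cH$, unless $\cH$ is even. In that case $g\ge4$. We replace two adjacent blocks
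$[2][2]$ by $[4]$ or, if all $m_i=2$, a string $[2][1][2]$ by $[5]$. This keeps the orders and
changes the parity. So it gives $\cH$, with $g-2$ nontrivial blocks, which settles the even
case $k=g$.

It remains to treat $c=1$. We have shown that every component $\cH'$ of genus at least two has
a list of order reversing blocks. Given a zero $P$, some nontrivial block $w_1\cdots w_n$ of
that list touches it, and then $P$ is an endpoint of $w_1$. Cut both cyclic words at $w_1$.
The remaining letters form a permutation $B$ whose top word begins and whose bottom word ends
with $w_2$, so it is irreducible. Thus $\cH'$ is given by a list $([1],B)$ in which $P$ is an
endpoint of the trivial block. This settles $k=2$.

For $k\ge3$ write $2(k-2)=m_1+\dots+m_j+p$ with $0\le p<m_{j+1}$. Let $\cH'$ be a component of
the stratum with orders $m_{j+1}-p,m_{j+2},\dots,m_s$, which has genus $g-k+2$. If $\cH$ has a
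parity, choose $\cH'$ with the same one. This is possible because odd components exist in genus
at least $2$ and even ones in genus at least $3$, counting hyperelliptic components, and $k<g$
in the even case. Take the list $([1],B)$ for $\cH'$, with $P$ of order $m_{j+1}-p$, and apply
the claim. The result has $k-1$ nontrivial blocks. By Lemma~\ref{lem:insert} and
(\ref{nonhyp}) it gives $\cH$.
\end{proof}

\section{Upper bound calculation}\label{S:upper}
\begin{notation}
We write $A\ls B$ when $A/B$ is bounded by a constant that does not depend on time.
\end{notation}

Eskin, Mirzakhani and Rafi define $\eps$-short saddle connections by means of extremal length.
All we need is that they include the saddle connections on the flat geodesic representatives of
any simple closed curve of extremal length at most $\eps$. Let $\cH_{j,\eps}$ be the set of
surfaces with $j$ disjoint, homologically independent, $\eps$-short saddle connections.
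We use their lattice point count in the following form.

\begin{theorem}[{\cite[Theorem~1.7]{EMR19}}]\label{thm:EMR}
For each $\delta>0$ there is $\eps>0$ with the following property. Let $\mathcal B,\mathcal B'$
be bounded subsets of the Teichm\"uller space of $S$, let $j\ge1$ and let $0\le\theta\le1$.
Consider the mapping classes $\phi$ for which some geodesic segment in $\cH$ of length $R$ runs
from $\mathcal B$ to $\phi\mathcal B'$ and spends a fraction at least $\theta$ of its time in
$\cH_{j,\eps}$. Their number is $O(e^{(d-j\theta+\delta)R})$.
\end{theorem}

For $\xi\in H^1(S,\Sigma;\R)$ put $\|\xi\|_X=\sup|\xi(\gamma)|/|\gamma|$, the supremum being over
the saddle connections of $X$. This is the norm of \cite{AGY06}. If $\|\xi\|_X$ is small, then
along the segment from $X$ to $X+\xi$ the norms, and hence also the flat lengths of all closed
curves, change by a factor $1+O(\|\xi\|_X)$; see \cite[\S5]{AG13}.

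\subsection{Short saddle connections}
We recall how flat surfaces degenerate; see \cite{Ra07,Mc13}. A sequence of surfaces with areas
bounded above and below has a subsequence converging to a stable curve with a holomorphic form on
each component. Call a component \emph{large} if its form is nonzero. The flat structures converge
on compact subsets of the large components. The pinched multicurve has extremal length, and hence
flat length, tending to zero. Up to $o(1)$, the area not carried by the large components lies in
flat cylinders whose cores are pinched.

\begin{lemma}\label{lem:short}
Suppose the vertical flow of $X$ is minimal and has $k$ disjoint invariant sets $E_1,\dots,E_k$ of
positive area. Let $t_n\to\infty$, $X_n=g_{t_n}X$ and $X'_n=X_n+\xi_n$, where
$\|\xi_n\|_{X_n}\to0$. Then for every $\eps>0$ we have $X'_n\in\cH_{c,\eps}$ for all large $n$.
\end{lemma}
\begin{proof}
It suffices to prove this along a subsequence. So assume that both $X_n$ and $X'_n$ converge, with
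pinched multicurves $\Gamma$ and $\Gamma'$.

View $E_i$ as a subset of $X_n$. It is invariant under the vertical flow. The horizontal flow on
$X_n$ for bounded time is the horizontal flow on $X$ for time $O(e^{-t_n})$, so it moves $E_i$ by
a set of area $o(1)$. Hence any embedded square of fixed size is, up to area $o(1)$, inside $E_i$
or outside it. Chaining squares gives the same for each large component, and for any cylinders
whose heights and circumferences are bounded above and below.

It also holds for cylinders of area bounded below whose cores are pinched. Indeed such a core is
not vertical, so we may apply the last statement at the later time when it has length one.
Consequently each $E_i$ contains, up to area $o(1)$, a large component or such a cylinder.
A large component contains a cylinder that avoids the nodes \cite{Ma86}, and this persists on $X_n$.

We thus obtain cylinders $C_1,\dots,C_k$ on $X_n$, with areas bounded below and circumferences
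bounded above, such that
$$p_{ij}:=\area(C_i\cap E_j)/\area(C_i)\to\delta_{ij}.$$
Each core $\alpha_i$ either belongs to $\Gamma$ or lies in a large component of its own.
The restriction to $E_j$ of the transverse measure $dx$ defines a cohomology class, whose value on
$\alpha_i$ is $p_{ij}\int_{\alpha_i}dx$. Since $\int_{\alpha_i}dx\ne0$ and $(p_{ij})$ is invertible,
the $\alpha_i$ are independent.

Now pass to $X'_n$. The height of a cylinder is computed from a saddle connection crossing it, which
may be taken no longer than the height plus the circumference. So the height changes by $o(1)$ times
this sum, and the $C_i$ persist with areas bounded below. Those whose circumference tends to zero
have cores in $\Gamma'$. The others have heights bounded below, so they are not crossed by $\Gamma'$
and they lie in large components. No two lie in the same one. Indeed, they are separated by $\Gamma$,
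whose flat length still tends to zero, so that it cannot meet a large component essentially.

Let $G$ consist of the saddle connections on the geodesic representatives of $\Gamma'$, including
both boundaries of any cylinder. Then $G$ is $k$-separating, and its members are $\eps$-short for
large $n$. If $\cH$ is hyperelliptic, $G$ is invariant under the involution. By Lemmas~\ref{lem:hyp}
and \ref{lem:even}, it has rank at least $c$.
\end{proof}

\subsection{The covering}
\begin{proposition}\label{prop:upper}
The set of $x\in\R_+^d$ for which $T_x$ is minimal with at least $k$ ergodic measures has dimension
at most $d-\frac c2$.
\end{proposition}
\begin{proof}
Fix suspension data $y_0$ for $\pi$ and let $X(x)=x+iy_0$. We work in a small ball $U$ of real parts,
whose double lies in a product chart. Put
$$\|\xi\|_{x,t}=\|e^t\xi\|_{g_tX(x)},\qquad B_t(x,\rho)=\{x+\xi:\|\xi\|_{x,t}\le\rho\}.$$
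From the definition, $\|\xi\|_{x,t}$ is nondecreasing in $t$, and for $t\ge0$
$$|\xi|\ls\|\xi\|_{x,t}\ls e^{2t}|\xi|,\qquad\|y_0\|_{x,t}\le e^{2t}.$$

Fix $\delta>0$ and take $\eps$ from Theorem~\ref{thm:EMR}. Let $S_t$ be the set of $x$ such that
$g_sX(x)\in\cH_{c,\eps}$ for all $s\in[\delta t,t]$. Let $F_m$ be the set of $\bar x\in U$ such that
$B_t(\bar x,1/t)\subset S_t$ for all $t\ge m$.

Suppose $x\in U$ and $T_x$ is minimal with at least $k$ ergodic measures. Some of these may be
singular, so add a small multiple of their sum to Lebesgue measure. The masses that the new measure
gives to the intervals form a vector $\bar x\in U$. The exchange $T_{\bar x}$ is conjugate to $T_x$,
and Lebesgue measure has at least $k$ ergodic components for it. By Lemma~\ref{lem:short}, $\bar x$
lies in some $F_m$. On $X(\bar x)$ the transverse measure with class $\bar x-x$ is dominated by the
one with class $\bar x$, so $x\in B_t(\bar x,1)$ for all $t$. It therefore suffices to bound the
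dimension of
$$E=\bigcap_{t\ge m}\ \bigcup_{\bar x\in F_m}B_t(\bar x,1).$$

Let $t$ be large. Choose a maximal disjoint family of sets $B_i=B_t(x_i,\frac1{2t})$ with $x_i\in F_m$.
If two such sets meet, the norms at their centers are comparable. So the $e^{-2t}$-neighborhood of $E$
is covered by sets $B_t(x_i,O(1))$, and its volume is
\begin{equation}\label{ieq:nbhd}
\ls t^d\vol\Big(\bigcup B_i\Big).
\end{equation}

For $x\in B_i$ the horocycle segment $x+sy_0$, $|s|\le e^{-2t}/2t$, lies in $S_t$. After applying
$g_{3t}$, every saddle connection has length at least a constant times $e^t/t$ at one end of this
segment. Under this condition the nondivergence theorem \cite[Theorem~6.3]{MW02} provides a fixed
compact set $\cK\subset\cH$ containing at least half of the image of the segment. By Fubini's theorem,
$$\vol\Big(\bigcup B_i\Big)\le2\vol(S'_t),\qquad S'_t=\{x\in S_t:g_{3t}X(x)\in\cK\},$$
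where $x$ is restricted to the double of $U$.

Lift to marked surfaces. The preimage of $\cK$ is covered by the images of finitely many product charts
under mapping classes. By Theorem~\ref{thm:EMR} with $R=3t$ and $\theta=(1-\delta)/3$, the points
$g_{3t}X(x)$ with $x\in S'_t$ meet
$$O\big(e^{3dt-c(1-\delta)t+3\delta t}\big)$$
of these charts. All these points have the same horizontal measured foliation. A differential is
determined up to sign by its two foliations \cite{GM91}, so within one chart they have the same imaginary
part. The map $x\mapsto g_{3t}X(x)$ is injective and multiplies the volume of real parts by $e^{3dt}$.
Each chart therefore accounts for volume $O(e^{-3dt})$ of $S'_t$.

By (\ref{ieq:nbhd}), the $e^{-2t}$-neighborhood of $E$ has volume $\ls t^de^{-(c-(c+3)\delta)t}$.
Hence $\Hdim E\le d-\frac c2+\frac{c+3}2\delta$. Now let $\delta\to0$.
\end{proof}

\section{Band diagrams}\label{S:bands}
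A \emph{band diagram} is a finite set of \emph{switches}, each carrying a top word and a bottom word, such
that every \emph{band} occurs in exactly one top word and one bottom word. Give the bands positive widths,
with the same top and bottom total at each switch. Each switch is then an interval with two partitions.
The associated exchange translates every top subinterval onto the bottom subinterval of the same band.
It is an oriented measured train track in another notation.

\subsection{The diagram of a normal form}
Take the list of Proposition~\ref{prop:normal}, with twist $\sigma>0$. We turn it into a diagram in three
steps.

First give the block $B_i$ the switch
$$\begin{pmatrix}W_i&z_1\\ z_1&W'_i\end{pmatrix},$$
where the top $z_1$ of each switch is joined to the bottom $z_1$ of the next. All these bands have width
$\sigma$. They form a closed curve, which we also call $z_1$. The first return map to the other top
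subintervals is the circle map of \S\ref{S:sep}.

Second, if $c\ge2$, we \emph{open} the block $[n]$. Its switch has the form
$$\begin{pmatrix}b&W&b'&z\\ z&b'&W'&b\end{pmatrix}.$$
Restrict to the open cone of widths of the form $\lambda_b=\lambda_a+\lambda_z$ and
$\lambda_{b'}=\lambda_a+\lambda_{z'}$, with new positive parameters $\lambda_a,\lambda_{z'}$.
Cut the switch at the right end of the top $b$ and at the left end of the bottom $b$. Merge the two outer
parts along the band $b$, and put a new switch in the middle of the band $b'$. This gives three switches
$$\begin{pmatrix}a&z\\ z&a\end{pmatrix},\qquad\begin{pmatrix}a&z'\\ z'&a\end{pmatrix},\qquad
\begin{pmatrix}W&z'\\ z'&W'\end{pmatrix}.$$
Here $a$ is a closed curve through the first two, and $z'$ is a closed curve through the last two.
We do this $c-1$ times, creating curves $a_2,z_2,\dots,a_c,z_c$. The block that remains has $n-2c+2\ge2$
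letters.

There are now $k-c$ nontrivial blocks, which we call \emph{leaves}. Third, at the switch of each leaf do one
step of Rauzy induction in which its curve $z$ loses. This moves $z$ in the top word to the place just before
some letter $w$ of the leaf, which is not the first letter.

Let $Z=\{z_1,\dots,z_c\}$. Let $\cA_1$ be the set of trivial blocks, let $\cA_j=\{a_j\}$ for $2\le j\le c$,
and let $\cA_{c+1},\dots,\cA_k$ be the alphabets of the leaves. We say that the elements of $\cA_i$ have
\emph{color} $i$. The union $\cA$ of $Z$ and the $\cA_i$ has $d$ elements, and the balanced positive widths
form the cone $\cP=\R_+^\cA$.

By construction $\cP$ is identified linearly with an open set of real parts of surfaces in $\cH$. The exchange
of the diagram, which we again write as $T_\lambda$, is a cross-section of the vertical flow.

The space $\R^\cA$ is the first homology of the thickened diagram. Let $\omega$ be its intersection form, and
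let $e_\alpha$, $\alpha\in\cA$, be the standard basis. For $a\in\cA_j$ with $j\le c$ we have, with the
appropriate sign convention,
\begin{equation}\label{eq:drift}
\omega(e_a,\lambda)=\delta_a(\lambda):=\lambda_{z_{j-1}}+\lambda_{z_j},\qquad\lambda_{z_0}:=0.
\end{equation}
For $z\in Z$ let $\delta_z(\lambda)$ be the total width of the bands that precede $z$ in the top words of its
switches. It involves no coordinate in $Z$.

\subsection{Moves}
A \emph{move} is a nonnegative integer matrix $M$ of determinant one such that, for all $\lambda\in\cP$, the
exchange $T_\lambda$ is a first return map of $T_{M\lambda}$, with itineraries that do not depend on $\lambda$
and are counted by $M$. Products of moves are moves.

All our moves are induced by orientation preserving homeomorphisms of the thickened diagram. So they preserve
$\omega$. The kernel of $\omega$ is spanned by the boundary curves, so they act on it through a finite group.

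\begin{lemma}\label{lem:twist}
For $\gamma\in Z\cup\cA_1\cup\dots\cup\cA_c$, the \emph{twist}
$\lambda\mapsto\lambda+\delta_\gamma(\lambda)e_\gamma$ is a move.
\end{lemma}
\begin{proof}
Let $\gamma=z\in Z$; the other case is the mirror image. Write $s=\delta_z(\lambda)=\sum s_i$, where $s_i$
comes from the $i$th switch along $z$. In each of these switches for $\lambda+se_z$, delete the initial segment
$[0,s)$. What is left is a copy of the switch for $\lambda$.

A point at position $\xi+s$ in the $i$th switch, with $\xi\ge s_i$, moves as $\xi$ does under $T_\lambda$.
If $\xi<s_i$, it follows $z$ through the deleted segments, losing $s_j$ at the $j$th switch. After one circuit
it is at position $\xi$ in the $i$th switch. It then leaves by the same band as $\xi$ does under $T_\lambda$.
\end{proof}

Next let $B$ be a leaf on the curve $z$. Consider a loop at $B$ in its labelled Rauzy diagram, with matrix $R$.
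Perform the same steps at the switch of $B$. Whenever $w$ loses from the top word, let $z$, which is then last,
lose to the same winner. This keeps $z$ just before $w$, so we return to the same diagram.

We obtain a move $\hat R$ that differs from the identity only in the rows of $B$. There it equals $R$ in the
columns of $B$, and has a vector $\br$ in the column of $z$. Everything added to this column is also added to
that of $w$, so $0\le\br\le Re_w$.

Fix a loop $\ell$ at $B$ for which $R$ and $\br$ are positive. To get one, follow a positive loop by a loop on
which $w$ loses from the top word. The latter exists: go to a vertex where the first top letter is last in the
bottom word, and let it win a full cycle.

\begin{lemma}\label{lem:loops}
Let $B$ be a leaf with $n$ letters. There are $\kappa\in(0,1)$ and $C$ such that, for each $\eps>0$ and all
large $\tau$, there are at least $e^{(1-2\eps)n\tau}$ loops at $B$, none an initial segment of another, such that
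\begin{enumerate}
\item[(i)] the entries of $R$ lie between $e^{(1-2\eps)\tau}$ and $e^\tau$;
\item[(ii)] $\|\hat R^{-1}\|\le Ce^\tau$;
\item[(iii)] $\hat R$ is within $Ce^{(1-\kappa)\tau}$ of a matrix of rank one.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the first return of Rauzy induction to the simplex of lengths whose path begins with $\ell$. It preserves
an ergodic probability measure equivalent to Lebesgue measure, and the logarithm of the factor by which it shrinks
the interval is integrable; see \cite{Ve82} and \cite[\S4]{AGY06}. So for almost every point, the matrix of the path
up to the end of the $j$th occurrence of $\ell$ has norm $e^{(\chi+o(1))j}$, for a constant $\chi>0$.

Take $j=\lfloor(1-\eps/2)\tau/\chi\rfloor$, and keep those paths whose norms lie in $[e^{(1-\eps)\tau},e^\tau]$.
Their simplices cover half of the measure. They begin and end with $\ell$, so the entries of each $R$ are comparable
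to one another, and its simplex has measure comparable to $\|R\|^{-n}$. This gives the count and (i).

The move $\hat R$ is a Rauzy matrix for an irreducible permutation on $n+1$ letters. If $y$ is a suspension datum for
that permutation, then so is $\hat R^{-1}y$, and its height vector is $\hat R^{\,\mathrm T}$ times that of $y$.
A suspension datum is bounded by a constant times its heights, and suspension data span the space.
So $\|\hat R^{-1}\|\le C\|\hat R\|$, giving (ii).

Each path contains a number of disjoint copies of $\ell$ that is at least a fixed multiple of $\tau$.
Write $R=R'R''$, with half of these copies in each factor. Then $\br=\br'+R'\br''$, with $\br'\le R'e_w$.
Each copy of $\ell$ at least doubles the sum of the entries, so $\|R'\|\le e^{(1-\kappa)\tau}$ for a suitable $\kappa$.
Each copy also contracts the Hilbert metric by a fixed factor. So $R'$ maps the positive cone into a cone of angle
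$O(e^{-\kappa\tau})$, after decreasing $\kappa$. This cone contains $R'\br''$ and the columns of $R$, and (iii) follows.
\end{proof}

\begin{lemma}\label{lem:measures}
Let $M_1,M_2,\dots$ be moves with positive entries, and let $\cP_\infty=\bigcap_nM_1\cdots M_n\overline\cP$.
For nonzero $\lambda\in\cP_\infty$ the exchange $T_\lambda$ is minimal and has exactly $\dim\cP_\infty$ ergodic
probability measures.
\end{lemma}
\begin{proof}
The argument is the usual one for Rauzy induction \cite{Ve78}. For each $n$, the domain of $T_\lambda$ is partitioned into
towers over the bands of the $n$th diagram, and the widths of the floors tend to zero. An invariant measure gives these bands
balanced weights $m^{(n)}\in\overline\cP$, with $m^{(n-1)}=M_nm^{(n)}$, and it is determined by them. Conversely, every such
sequence of weights defines an invariant measure. So the cone of invariant measures is isomorphic to $\cP_\infty$.

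By positivity, every nonzero invariant measure charges every floor and so has full support. Hence the decomposition of
$T_\lambda$ into periodic and minimal components has a single component, which is minimal.
\end{proof}

\section{Lower bound calculation}\label{S:lower}
Fix a small $\eps>0$ and a large $n_0$, and put
$$\tau_n=n+n_0,\qquad t_n=\tau_1+\dots+\tau_n,\qquad K_n=e^{\eps\tau_n}.$$
In this section $C$ and the constants in $O(\cdot)$ depend only on the diagram and the loops $\ell$, and not on $\eps$.
We take $\kappa$ to be valid for all leaves. Vectors are measured in the $\ell^1$ norm, and $\Delta_i$ is the simplex spanned
by the $e_\alpha$ with $\alpha\in\cA_i$.

\subsection{A tree of cones}
\begin{proposition}\label{prop:tree}
Let $\eta>0$. If $n_0$ is large, there is a tree whose vertices at level $n$ are products $\Phi_n=M_1\cdots M_n$ of moves, and
there are numbers $L_n$ with $L_0=1$ and $e^{\tau_n}\le L_n/L_{n-1}\le e^{\tau_n}K_n^C$, such that the following hold with
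$\tau=\tau_n$ and $K=K_n$.
\begin{enumerate}
\item[(a)] Every $\Phi_{n-1}$ has the same number of children. This number is at least $e^{(d-c)\tau}K^{-C}$, and the cones
$\Phi_n\cP$ are disjoint.
\item[(b)] $M_n$ is positive. Its entries are at most $K^C$ in the rows of $Z$, and are $e^\tau K^{O(1)}$ in the other rows.
\item[(c)] $\|M_n^{-1}\|\le e^\tau K^C$ and $\|\wedge^{k+1}M_n\|\le e^{(k+1-\kappa)\tau}K^C$.
\item[(d)] Every column $v_\alpha$ of $\Phi_n$ has norm $L_nK^{O(1)}$.
\item[(e)] If $\alpha$ has color $i$, then $v_\alpha/|v_\alpha|$ is within $\eta$ of $\Delta_i$.
\end{enumerate}
\end{proposition}
\begin{proof}
We multiply on the right by one move at a time and follow the columns $v_\alpha$ of the product. A twist about $\gamma$ adds
$v_\gamma$ to the columns of the letters occurring in $\delta_\gamma$.

We first describe a \emph{round} of duration $\tau'\in\{0,\tau\}$. Assume that all columns have norm at most $LK^{c+2}$, and that
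those outside $Z$ have norm at least $L$. Put
$$b=c+3,\qquad H_j=\lceil e^{\tau'}K^{b(c+1-j)}\rceil,\qquad L'=Le^{\tau'}K^{b(c+1)}.$$

\emph{Step 1.} If $\tau'=\tau$, apply in each leaf any of the loops of Lemma~\ref{lem:loops}, and twist about each $a\in\cA_j$,
$j\le c$, any number $n_a\in[H_j,2H_j]$ of times. If $\tau'=0$, use the loop $\ell$ and $n_a=H_j$. These moves commute.
Afterwards
$$v_{z_j}=\sum_{a\in\cA_j}n_av_a+\text{(terms of relative size $O(1/K)$)}.$$
Each leaf column is a nonnegative combination of the old columns of that leaf. All norms are at most $L'$.

\emph{Step 2.} Twist about each $z_j$ exactly $m_j=\lceil L'K^j/|v_{z_j}|\rceil$ times. For $a\in\cA_j$, the column $v_a$ now equals
$m_jv_{z_j}$ up to relative error $O(1/K)$, and its norm is comparable to $L'K^j$. The leaf columns have norm $O(L'K^c)$.
In each leaf the last top letter $u$ comes after $z$, so $v_u$ is unchanged.

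\emph{Step 3.} In each leaf let $u$ win $\lceil L'K^{c+1}/|v_u|\rceil$ full cycles, and then apply $\ell$. The cycles add this many
copies of $v_u$ to at least one column of the leaf, and $\ell$ spreads them to all the others. So each leaf column is now a multiple
of the earlier $v_u$, up to relative error $O(1/K)$, and its norm is comparable to $L'K^{c+1}$.

At the end of the round the assumption on norms holds with $L'$ in place of $L$. The columns in $Z$ have norm at least $Le^{\tau'}$.
Each normalized column of color $i$ is within $O(1/K)$ of the convex hull of the previous ones of that color. All exponents in Steps 2
and 3 are $K^{O(1)}$.

Start with $\Phi_0$ equal to the identity. Let $M_n$ consist of one round of duration $\tau_n$, followed by $d$ rounds of duration zero.
The only choices are those in the first Step 1. Property (d) is clear. So is (e), because $\sum1/K_n$ is small when $n_0$ is large.

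Write $M_n=M'M''$, where $M'$ is the first Step 1. The entries of $M''$ are at most $K^C$. The matrix of each round has positive diagonal,
and its positive entries form a strongly connected graph on $\cA$. So $M''$ is positive. The rows of $M'$ in $Z$ are those of the identity,
and every other row has largest entry $e^\tau K^{O(1)}$. This proves (b).

The commuting factors of $M'$ change disjoint sets of rows, and each depends only on its own coordinates and those in $Z$. So
$\|M'^{-1}\|\le e^\tau K^C$ by Lemma~\ref{lem:loops}(ii). As $\det M''=1$, we also have $\|M''^{-1}\|\le K^C$. By (\ref{eq:drift}) the twists
contribute to $M'$ a term of rank $c$. By Lemma~\ref{lem:loops}(iii) each of the $k-c$ leaves contributes a term of rank one, up to
$O(e^{(1-\kappa)\tau})$. This proves (c).

Each of the $d-c$ letters outside $Z$ contributes a factor of at least $e^\tau K^{-2}$ to the number of choices. Finally, a point
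$\lambda\in M_n\cP$ determines these choices. The loops are read off by Rauzy induction at the leaves. Step 2 forces
$\lambda'_a<\lambda'_{z_j}$ for $\lambda'=M'^{-1}\lambda$ and $a\in\cA_j$, so $n_a=\lfloor\lambda_a/\delta_a(\lambda)\rfloor$.
This proves (a).
\end{proof}

We fix $\eta$ small in terms of $d$. Note that $\log L_n=(1+O(\eps))t_n$.

\begin{lemma}\label{lem:limit}
Along every branch of the tree, $\cP_\infty=\bigcap\Phi_n\overline\cP$ spans a subspace $V$ of dimension $k$ and contains unit vectors within
$\eta$ of each $\Delta_i$. For large $n$, every unit vector of $\Phi_n\cP$ is within $e^{-\kappa t_n/2}$ of $V$.
\end{lemma}
\begin{proof}
By (e) and compactness, $\cP_\infty$ contains such unit vectors $w_1,\dots,w_k$, and they are uniformly independent. Let $V$ be their span.
If $v\in\Phi_n\overline\cP$ is a unit vector, then (c) and (d) give
$$|v\wedge w_1\wedge\dots\wedge w_k|\le K_n^CL_n^{-(k+1)}\prod_{j\le n}\|\wedge^{k+1}M_j\|\le e^{-(\kappa-C\eps)t_n}.$$
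This proves the last assertion, and shows that $\cP_\infty\subset V$.
\end{proof}

By Lemma~\ref{lem:measures}, every nonzero point of every $\cP_\infty$ gives a minimal flow with exactly $k$ ergodic measures. It remains to
show that there are many such points.

\subsection{The fast directions}
Let $Y$ be the span of the $e_z$ with $z\in Z$. Let $p$ be the projection along $Y$ onto the other coordinates, and let $\lambda_Z$ denote the
coordinates of $\lambda$ in $Z$. In the next lemma $a$ ranges over $\cA_1\cup\dots\cup\cA_c$.

\begin{lemma}\label{lem:fast}
For every vertex $\Phi_n$, $n\ge1$, and every $y\in Y$,
\begin{gather}
|y|\le C\max_a|\omega(v_a,y)|/|v_a|,\label{ieq:trans}\\
L_nK_n^{-C}|y|\le|(\Phi_n^{-1}y)_Z|\le|\Phi_n^{-1}y|\le L_nK_n^C|y|.\label{ieq:fast}
\end{gather}
\end{lemma}
\begin{proof}
For $a\in\cA_j$, property (e) and (\ref{eq:drift}) give
$$\omega(v_a,y)/|v_a|=y_{z_{j-1}}+y_{z_j}+O(\eta|y|),$$
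which implies (\ref{ieq:trans}). Put $y_n=\Phi_n^{-1}y$. Since moves preserve $\omega$, we have $\omega(e_\alpha,y_n)=\omega(v_\alpha,y)$ for
all $\alpha$. For $\alpha=a$ the left side depends only on $(y_n)_Z$, so the first inequality in (\ref{ieq:fast}) follows.

The same identity shows that $y_n=y'_n+y''_n$, with $y'_n\in\ker\omega$ and $|y''_n|\le L_nK_n^C|y|$. Measure $\ker\omega$ in a norm invariant
under all moves. Then by (c),
$$|y'_{n+1}|\le|y'_n|+C\|M_{n+1}^{-1}\|\,|y''_n|+C|y''_{n+1}|\le|y'_n|+L_{n+1}K_{n+1}^C|y|.$$
Summing over $n$ gives the last inequality.
\end{proof}

By (b), $|p\lambda|\ge\frac12|\lambda|$ on the cones of level $n\ge1$. The \emph{cell} of $\Phi_n$ is the simplex
$$Q=\{\lambda\in\Phi_n\cP:|p\lambda|<1\}.$$
By (d) its volume is $L_n^{-d}K_n^{O(1)}$. Let $\nu_Q$ be normalized Lebesgue measure on $Q$. The next lemma says that, although the children
of $Q$ fill only a fraction of about $e^{-c\tau}$ of it, almost none of this loss is visible after projecting along $Y$.

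\begin{lemma}\label{lem:project}
Let $Q$ be a cell of level $n\ge1$ and let $\bar\nu$ be the average of $\nu_{Q'}$ over its children $Q'$. Then
$p_*\bar\nu\le K_{n+1}^C\,p_*\nu_Q$.
\end{lemma}
\begin{proof}
Write $\tau=\tau_{n+1}$ and $K=K_{n+1}$. By (a) and the volume estimate, $\bar\nu$ has density at most $e^{c\tau}K^C/\vol(Q)$.

Consider a fiber of $p$ that meets some child, and let $s$ be the value of $|p\lambda|/L_n$ on it. Use the coordinates
$\lambda'=\Phi_n^{-1}\lambda$. By (b) and (d), the points of the fiber that lie in a child satisfy
$$0<\lambda'_z\le se^{-\tau}K^C\quad(z\in Z),\qquad\lambda'_\alpha\ge sK^{-C}\quad(\alpha\notin Z).$$
By (\ref{ieq:fast}), $\lambda'_Z$ is an affine coordinate on the fiber, and the other coordinates are $K^C$-Lipschitz functions of it.
As $\eps$ is small, the fiber therefore meets $Q$ in a set that contains a $c$-dimensional cube of side $sK^{-C}$, for a larger $C$.
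It meets the children inside a cube of side $se^{-\tau}K^C$. The ratio of the two volumes cancels the factor $e^{c\tau}$ in the density.
\end{proof}

\subsection{A mass distribution}
Choose a branch of the tree at random, taking the children of each vertex with equal probability. Let $Q_n$ be its cells, and let $\mu_n$ be
the expectation of $\nu_{Q_n}$. By (a) and the volume estimate,
\begin{equation}\label{ieq:density}
\mu_n\le e^{(c+C\eps)t_n}\vol.
\end{equation}

By Lemma~\ref{lem:limit}, the convex set $Q_\infty=\bigcap Q_n$ contains a $k$-dimensional disc of radius $2\rho_0$, where $\rho_0>0$ depends
only on $d$. Let $\nu_\infty$ be normalized $k$-dimensional volume on the set of points of $Q_\infty$ at distance at least $\rho_0$ from its
relative boundary. Let $\mu$ be the expectation of $\nu_\infty$.

\begin{proposition}\label{prop:frostman}
For all small $r$ and every ball $B$ of radius $r$, we have $\mu(B)\le r^{d-c/2-C\eps}$.
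\end{proposition}
\begin{proof}
Define $m$ by $L_m^{-2}\le r<L_{m-1}^{-2}$. Let $n\ge m$ be least with $e^{-\kappa t_n/2}\le r$. Then
\begin{equation}\label{eq:times}
t_m=(\tfrac12+O(\eps))\log\tfrac1r,\qquad t_n=O(\log\tfrac1r).
\end{equation}

We first compare $\mu$ with $\mu_n$. Fix a branch for which $B$ contains a point $x$ of the support of $\nu_\infty$. Then
$\nu_\infty(B)\le Cr^k$. The convex body $Q_n$ has bounded diameter, lies within $O(r)$ of $V$, and contains the disc of radius $\rho_0$ about
$x$ in $V$. The $(d-k)$th root of the volume of its sections orthogonal to $V$ is concave, by the Brunn--Minkowski inequality. So on the
concentric disc of half the radius, this volume is comparable to its maximum. Hence $\nu_{Q_n}(B')\ge r^k/C$, where $B'$ is the ball concentric
with $B$ of radius $Cr$. Taking expectations gives
$$\mu(B)\le C\mu_n(B').$$

Next we compare $\mu_n$ with $\mu_m$. Let $Q$ be a cell of level $m$, and let $\mu_{Q,n}$ be the expectation of $\nu_{Q_n}$ given that $Q_m=Q$.
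Applying Lemma~\ref{lem:project} at the levels from $m$ to $n-1$ gives
$$\mu_{Q,n}(B')\le\mu_{Q,n}(B'+Y)\le e^{C\eps t_n}\nu_Q(B'+Y).$$
Only cells that meet $B'$ matter. Suppose $\lambda_0\in Q\cap B'$ and $\lambda\in Q\cap(B'+Y)$. Then $\lambda-\lambda_0=y+O(r)$ for some
$y\in Y$. For the columns $v_a$ of $\Phi_m$,
$$|\omega(v_a,\lambda-\lambda_0)|=|\omega(e_a,\Phi_m^{-1}(\lambda-\lambda_0))|\le K_m^C/L_m.$$
By (\ref{ieq:trans}) and (d), it follows that $|y|\le Cr+K_m^CL_m^{-2}$. So $Q\cap(B'+Y)$ lies in the ball $B''$ concentric with $B$ of radius
$K_m^Cr$. Averaging over $Q$ and using (\ref{ieq:density}), we get
$$\mu_n(B')\le e^{C\eps t_n}\mu_m(B'')\le e^{C\eps t_n}e^{(c+C\eps)t_m}(K_m^Cr)^d.$$
Together with (\ref{eq:times}) this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The measure $\mu$ is carried by real parts of surfaces in $\cN_k$. By Proposition~\ref{prop:frostman} and the mass distribution principle, this
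set has dimension at least $d-\frac c2-C\eps$. It is covered by countably many charts, so $D\ge d-\frac c2-C\eps$. Letting $\eps\to0$, and using
Proposition~\ref{prop:upper} for the other inequality, we obtain $D=d-\frac c2$. Lemma~\ref{lem:local} completes the proof.
\end{proof}

\section{Directions on a typical surface}\label{S:directions}
\begin{proof}[Proof of Theorem~\ref{thm:directions}]
In a product chart $U\times U'$, write $\cN_k=N\times U'$. We have shown that $\Hdim N=d-\frac c2$. The directions near the vertical on the
surface $x+iy$ correspond smoothly to the points $x+sy$ of a line, and $\Theta_k$ corresponds to the intersection of this line with $N$.

Fix $y$. If $c\ge3$, the projection of $N$ along $y$ has dimension less than $d-1$, so almost every line parallel to $y$ misses $N$. If $c\le2$,
almost every such line meets $N$ in a set of dimension at most $1-\frac c2$, by \cite[Theorem~7.7]{Mat95}. Cover $\cH$ by countably many product
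charts, and apply this to the rotations of $X$ by rational angles. This gives all the upper bounds.

Now let $c=1$ and $0<s<\frac12$. The Borel set $N$ has a compact subset of positive finite $(d-1+s)$-dimensional Hausdorff measure. By the slicing
theorem \cite[Theorem~10.10]{Mat95}, for almost every $y\in U'$ there is a set of positive measure of lines parallel to $y$ which meet this subset
in dimension $s$. So $\Hdim\Theta_k(X)\ge s$ on a set of surfaces of positive measure. This property is invariant under scaling and under $\SL_2\R$.
By ergodicity \cite{Ma82,Ve82} it holds almost everywhere. Finally let $s\to\frac12$.
\end{proof}

\end{document}
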